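\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conv}[prop]{Convention}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\Cr}{{\mathrm{Cr}}}
\DeclareMathOperator{\Aut}{Aut}
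\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[The stable range for linear actions]{The stable range for linear actions of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any two generically free linear actions of a finite group on $\bP^n$ become equivariantly birational after multiplication by $\bP^n$. We prove that $\bP^{n-1}$ does not suffice, for any $n\ge 2$, and we find the optimal bound for vector spaces as well. The main tool is a new birational invariant, assembled from tori acting on the fibers of Fano fibrations.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

Fix an algebraically closed field $k$ of characteristic zero and a finite group $G$. A central problem of equivariant birational geometry is to classify the \emph{linear} actions of $G$, on a representation $V$ or on $\bP(V)$, up to equivariant birationality $\sim_G$. The stable version of this problem is trivial. If $G$ acts generically freely on $\bP(V)$ and $\bP(W)$, both of dimension $n$, then the No-Name Lemma gives
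\begin{equation}
\label{eqn.noname}
\bP(V)\times\bP^n\sim_G\bP(V)\times\bP(W)\sim_G\bP(W)\times\bP^n.
\end{equation}
Here and below, $G$ acts trivially on factors written as $\bP^m$ or $\bA^m$. Thus the products $\bP(V)\times \bP^m$ lose all memory of $V$ somewhere between $m=0$ and $m=n$. We determine how late this can happen.

For $m=0$, linear actions have been distinguished by means of
\begin{itemize}
\item the determinant of Reichstein and Youssin \cite{RY}, which classifies representations of abelian groups,
\item the equivariant Burnside group \cite{BnG}, in which the classes of linear actions were computed by Kresch and Tschinkel \cite{KT}, see also \cite{TYZ},
\item birational rigidity and the Sarkisov program, see, e.g., \cite{CDK}, \cite{CMS}.
\end{itemize}
These tools have led to the solution in \cite{CTZ} of the problem of Dolgachev and Iskovskikh \cite[Section 9]{DI} on linear actions on $\bP^2$; a recent survey is \cite{KTsurvey}. Stabilization is hard on all of them. The determinant vanishes after multiplication by $\bP^1$, the examples obtained from incompressible symbols in \cite[Sections 10, 11]{KT} become birational (Remark \ref{rem.KT}), and a product with $\bP^1$ is never rigid. We know of no earlier result ruling out that some fixed $m$ works for all groups and all $n$.

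Our main theorem is that \eqref{eqn.noname} is optimal in every dimension.

\begin{theo}
\label{thm.main}
Let $n\ge 2$.
\begin{enumerate}
\item There is a finite group $G$ with two generically free linear actions on $n$-dimensional projective spaces such that
\[ \bP(V)\times\bP^{n-1}\not\sim_G\bP(W)\times\bP^{n-1}. \]
\item For any finite group $G$, any two faithful $n$-dimensional representations satisfy
\[ V\times\bA^{n-1}\sim_G W\times\bA^{n-1}. \]
\item There is a finite group $G$ with two faithful $n$-dimensional representations such that
\[ V\times\bA^{n-2}\not\sim_G W\times\bA^{n-2}. \]
\end{enumerate}
\end{theo}

The groups are $(\bZ/p)^n\rtimes\fS_{n+1}$ in (1) and the reflection group $\bZ/p\wr\fS_n$ in (3), for any prime $p$ in a suitable arithmetic progression. In a smaller range of $m$ we get a complete classification. Let $\zeta$ be a primitive $p$th root of unity, and identify $(\bZ/p)^n$ with the group of $x\in\bF_p^{n+1}$ with $\sum x_i=0$. For $a\in\bF_p^\times$, let $V_a=k^{n+1}$ be the representation in which $x$ acts by $\mathrm{diag}(\zeta^{ax_i})$ and $\fS_{n+1}$ permutes the coordinates.

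\begin{theo}
\label{thm.classification}
Let $m\ge0$ and $n\ge 2m+2$, and let $G=(\bZ/p)^n\rtimes\fS_{n+1}$, with $p$ a prime that is sufficiently large in terms of $n$. Every generically free linear action of $G$ on an $n$-dimensional projective space is isomorphic to some $\bP(V_a)$, and
\[ \bP(V_a)\times\bP^m\sim_G\bP(V_b)\times\bP^m\quad\Longleftrightarrow\quad a=\pm b. \]
\end{theo}

Already for $m=0$ this is finer than the determinant, which only sees $\pm a^n$. The case $n=2$ is contained in \cite{CTZ}.

The actions above differ by automorphisms of $G$. The question in \cite{DI} was about conjugacy of \emph{subgroups} in the Cremona group $\Cr_n$, and here too no bounded stabilization is enough.

\begin{theo}
\label{thm.subgroups}
For every $m\ge 0$, with $n=4^{m+3}-2$, there are two isomorphic finite subgroups of $\GL_n$ which are not conjugate in $\Cr_{n+m}$.
\end{theo}

These results come from an invariant $\theta$ of rationally connected $G$-varieties $X$ (Theorem \ref{thm.theta}). It is defined when $G$ has a normal elementary abelian Sylow $p$-subgroup $A$, with $p$ large compared to $\dim(X)$. Birationally, $X$ is a tower of Fano fibrations, and this filters $A$. By the boundedness of Fano varieties, each graded piece of $A$ lies in a torus acting on the corresponding fiber, and so acquires an integral structure. These lattices depend on the tower. However, let $U$ be an absolutely irreducible rational representation of $G/A$ with
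\[ \dim(U)>\dim(X)-\rk(A). \]
We show that a determinant formed from the $U$-isotypic parts of the lattices is independent of all choices. When $U$ is trivial, this gives back the Reichstein--Youssin determinant of a linear action. When $U$ is large, the invariant survives many stabilizations. The lower bound on $p$ comes from Birkar's theorem and is not explicit.

Several ingredients have antecedents. Boundedness of Fano varieties was applied to finite groups of birational maps by Prokhorov and Shramov \cite{PS}. That large abelian actions come from tori acting on suitable fibrations is a theme of Moraga's work, surveyed in \cite{Moraga}; for toric threefolds, see \cite{CDK}. To compare towers we use a coarse form of the Sarkisov program, obtained from the finiteness of models as in Hacon and McKernan \cite{HM}. The Sarkisov program was combined with boundedness, for another purpose, in \cite{BLZ}. The Fano fibrations attached to adjoint divisors are familiar from work on Manin's conjecture, see \cite{LT}.

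In Section \ref{sect.gen} we state the results that we quote. In Section \ref{sect.fano} we construct a connected family of Fano models of a $G$-variety. In Section \ref{sect.tori} we produce tori on their fibers, and in Section \ref{sect.inv} we define $\theta$ and prove its invariance. Theorems \ref{thm.main} and \ref{thm.classification} are proved in Section \ref{sect.linear}, and Theorem \ref{thm.subgroups} in Section \ref{sect.subgroups}.

\section{Generalities}
\label{sect.gen}

A \emph{$G$-variety} is an irreducible variety over $k$ with a regular action of $G$, which need not be faithful. We call a variety rationally connected if its smooth projective models are. A \emph{fibration} is a dominant $G$-equivariant rational map $X\dashrightarrow S$ whose geometric generic fiber is irreducible and rationally connected; we then view $k(S)$ as a subfield of $k(X)$. If $X\dashrightarrow S$ and $X\dashrightarrow X_0$ are fibrations and $k(X_0)\subseteq k(S)$, then $S\dashrightarrow X_0$ is a fibration.

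A \emph{$G$-torus on $X$} is a torus $T$ over $k$ with a $G$-action by group automorphisms, together with a rational action of $T\rtimes G$ on $X$ that extends the given one and is faithful on $T$. Thus $T$ is a subgroup of $\Bir(X)$, normalized by $G$. The action is regular on some smooth projective model, by \cite{Brion} and equivariant resolution. We write $N(T)$ for the cocharacter lattice. After a compatible choice of roots of unity, the $\ell$-torsion $T[\ell]$ is identified with $N(T)/\ell N(T)$, and the kernel of an isogeny with the cokernel of the map of lattices. The minimal number of generators of a finite abelian group is denoted by $\rk$.

We quote four results. The last three hold over any algebraically closed field of characteristic zero, and will be applied to geometric generic fibers.

\begin{lemm}[No-Name Lemma; {\cite[Lemma 4.4]{CGR}, \cite[Lemma 3.1]{KTsurvey}}]
\label{lem.noname}
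If $G$ acts generically freely on $X$, then every $G$-vector bundle on $X$ is equivariantly trivial over a dense invariant open subset.
\end{lemm}

\begin{theo}[Koll\'ar--Zhuang {\cite[Section 3]{KZ}}]
\label{thm.KZ}
An abelian $\ell$-group acting faithfully on a rationally connected variety of dimension $n$ has rank at most $\ell n/(\ell-1)$. In particular, the rank is at most $n$ if $\ell>n+1$.
\end{theo}

A \emph{Fano variety} is a normal projective variety with klt singularities and ample anticanonical $\bQ$-divisor. It is rationally connected \cite{Zhang}. It is \emph{$\frac12$-lc} if all log discrepancies are at least $\frac12$. We use boundedness in its usual equivalent form.

\begin{theo}[Birkar {\cite[Theorem 1.1]{Birkar}}]
\label{thm.BAB}
For every $d$ there are integers $e$ and $M$ such that, for every $\frac12$-lc Fano variety $F$ of dimension at most $d$, the system $|-eK_F|$ embeds $F$ as a subvariety of degree at most $M$ in a projective space of dimension at most $M$.
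\end{theo}

A birational map of normal projective varieties is a \emph{birational contraction} if its inverse contracts no divisor. Let $Z$ be smooth, projective and rationally connected, so that $\Pic(Z)$ is a lattice. A birational contraction $\phi\colon Z\dashrightarrow Z'$ is a \emph{semiample model} of $D\in\Pic(Z)_\bQ$ if $\phi_*D$ is $\bQ$-Cartier and semiample, and on a common resolution, with maps $\alpha$ to $Z$ and $\beta$ to $Z'$, we have
\begin{equation}
\label{eqn.model}
\alpha^*D=\beta^*\phi_*D+E_D,\qquad E_D\ge0.
\end{equation}
The divisor $E_D$ is $\beta$-exceptional and depends linearly on the class $D$. The section ring $R(Z,D)$ equals $R(Z',\phi_*D)$, and the prime divisors in the stable base locus of $D$ are the components of $\alpha_*E_D$.

\begin{theo}[Birkar--Cascini--Hacon--McKernan {\cite[Corollary 1.1.5, Theorem 3.9.1]{BCHM}}]
\label{thm.BCHM}
Let $\Pi\subset\Pic(Z)_\bR$ be a rational polytope of ample classes. The set of $H\in\Pi$ with $K_Z+H$ pseudo-effective is a finite union of rational polytopes $\Pi_i$ such that, for each $i$, the classes $K_Z+H$ with rational $H\in\Pi_i$ have a common semiample model.
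\end{theo}

To pass from the statement in \cite{BCHM} to this one, write the vertices of $\Pi$ as sums of a fixed general ample $\bQ$-divisor and general effective $\bQ$-divisors with small coefficients.

\section{Fano models}
\label{sect.fano}

In this section, $X$ is a rationally connected $G$-variety of positive dimension.

\begin{defi}
\label{def.fano}
A \emph{Fano model} of $X$ is an equivariant morphism $g\colon Y\to S$ of normal projective $G$-varieties, with an equivariant birational map $X\dashrightarrow Y$, such that $g_*\cO_Y=\cO_S$ and the geometric generic fiber of $g$ is a $\frac12$-lc Fano variety of positive dimension.

A Fano model $Y'\to S'$ \emph{refines} $Y\to S$ if the induced map $Y\dashrightarrow Y'$ is a birational contraction and $k(S)\subseteq k(S')$, this inclusion being induced by a morphism $S'\to S$.
\end{defi}

Let $Z$ be a smooth projective $G$-model of $X$. We call an ample class $H\in\Pic(Z)_\bR$ \emph{critical} if $K_Z+H$ is pseudo-effective but not big. Since $K_Z$ is not pseudo-effective, each ray of ample classes contains exactly one critical class. By Theorem \ref{thm.BCHM}, this class is rational if the ray is. For a rational $G$-invariant critical class $H$, we consider the $G$-varieties
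\[ S_H:=\Proj R(Z,K_Z+H),\qquad Y_H:=\Proj R(Z,K_Z+(1+\epsilon)H), \]
where $\epsilon>0$ is rational and sufficiently small.

\begin{lemm}
\label{lem.adjoint}
The variety $Y_H$ is independent of $\epsilon$, and $Y_H\to S_H$ is a Fano model. The map $Z\dashrightarrow Y_H$ is a birational contraction. It contracts exactly the prime divisors in the stable base locus of $K_Z+H$.
\end{lemm}

\begin{proof}
By Theorem \ref{thm.BCHM}, there are a rational $\epsilon_0>0$ and a common semiample model $Z_1$ of the classes
\[ D_s:=K_Z+(1+s)H,\qquad s\in[0,\epsilon_0]\cap\bQ. \]
For $0<s<\epsilon_0$, the divisor $D_s$ on $Z_1$ is big, and it is trivial on a curve exactly when $D_0$ and $D_{\epsilon_0}$ both are. So all these $D_s$ define the same birational morphism $Z_1\to Y:=Y_H$, and the morphisms defined by $D_0$ and $D_{\epsilon_0}$ factor through it. Hence $Y$ is also a common semiample model, and we have a morphism $g\colon Y\to S_H$ with $g_*\cO_Y=\cO_{S_H}$. Its fibers have positive dimension, because $D_0$ is not big.

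Let $H_Y$ be the push-forward of $H$. Then $K_Y+H_Y$ is pulled back from $S_H$, and $K_Y+(1+s)H_Y$ is ample for $0<s<\epsilon_0$. It follows that $K_Y$ and $H_Y$ are $\bQ$-Cartier and that $-K_Y$ is $g$-ample. Choose an effective $\Delta\sim_\bQ H$ with smooth support and coefficients at most $\frac12$. The pair $(Z,\Delta)$ is $\frac12$-lc, and by \eqref{eqn.model} so is its push-forward to $Y$. Therefore $Y$ and the geometric generic fiber of $g$ are $\frac12$-lc.

As $Y$ is a semiample model of $D_0$, it contracts the divisors in the stable base locus of $D_0$. Conversely, for sufficiently divisible $e$, the subsystem $|eD_0|+|e\epsilon H|$ of $|eD_\epsilon|$ embeds the complement of this locus. So no other divisor is contracted.
\end{proof}

We call the Fano models $Y_H\to S_H$, for all choices of $Z$ and $H$, the \emph{adjoint models} of $X$.

\begin{prop}
\label{prop.connected}
Any two adjoint models of $X$ are joined by a finite sequence of adjoint models in which, of any two consecutive terms, one refines the other.
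\end{prop}

\begin{proof}
Let $\pi\colon Z'\to Z$ be an equivariant birational morphism of smooth projective models. Choose an invariant effective exceptional divisor $E$ with $-E$ relatively ample. For small rational $\delta>0$, the class $H':=\pi^*H-\delta E$ is ample, and in
\[ K_{Z'}+sH'=\pi^*(K_Z+sH)+(K_{Z'/Z}-s\delta E),\qquad 1\le s\le2, \]
the last term is effective and exceptional. So $H'$ is critical and gives the same Fano model as $H$. We may therefore assume that our two models come from critical classes $H\ne H'$ on the same $Z$.

Apply Theorem \ref{thm.BCHM} to
\[ \Pi:=\{aH+bH'\,|\,a,b\ge0,\ \eta\le a+b\le1\}, \]
with rational $\eta>0$ so small that $K_Z+aH+bH'$ is not pseudo-effective for $a+b\le\eta$. The union of the $\Pi_i$ is a convex rational polytope containing $H$ and $H'$. The critical classes in $\Pi$ form its side facing the origin, a polygonal path from $H$ to $H'$ with rational vertices. We can cut this path into finitely many rational segments, each lying in some $\Pi_i$.

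Let $[H_0,H_2]$ be such a segment, $H_1$ its midpoint, and $Z_1$ a common semiample model. It suffices to show that the model of $H_1$ refines that of $H_0$; the case of $H_2$ is symmetric. On $Z_1$, a curve on which $K_{Z_1}+H_1$ is trivial is also trivial for $K_{Z_1}+H_0$. This gives the morphism $S_{H_1}\to S_{H_0}$. In the notation of \eqref{eqn.model},
\[ 2E_{K_Z+H_1}=E_{K_Z+H_0}+E_{K_Z+H_2}. \]
So every prime divisor in the stable base locus of $K_Z+H_0$ lies in that of $K_Z+H_1$. By Lemma \ref{lem.adjoint}, $Y_{H_0}\dashrightarrow Y_{H_1}$ is a birational contraction.
\end{proof}

The next two lemmas supply Fano models that are compatible with a given torus.

\begin{lemm}
\label{lem.relative}
Let $X\dashrightarrow X_0$ be a fibration of positive relative dimension, and $T$ a $G$-torus on $X$ acting trivially on $X_0$. Then there is an adjoint model $Y\to S$ with $k(X_0)\subseteq k(S)$, such that $T$ acts regularly on $Y$ and $S$.
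\end{lemm}

\begin{proof}
Take $X_0$ projective, and choose a smooth projective model $Z$ with a regular action of $T\rtimes G$ and a morphism $\pi\colon Z\to X_0$. Choose an invariant ample $H_0\in\Pic(Z)_\bQ$, scaled so that it is critical on the geometric generic fiber of $\pi$. By Theorem \ref{thm.BCHM}, some multiple of $K_Z+H_0$ has a nonzero section on this fiber. Hence $K_Z+H_0+\pi^*D$ is $\bQ$-linearly equivalent to an effective divisor, for a sufficiently ample invariant divisor $D$ on $X_0$.

Put $H:=H_0+2\pi^*D$. Then $K_Z+H$ is pseudo-effective, and it is not big, since it is not big on the generic fiber. So $H$ is critical. For sufficiently divisible $e$, the system $|e(K_Z+H)|$ contains $|e\pi^*D|$ plus a fixed divisor, which gives $k(X_0)\subseteq k(S_H)$. Finally, line bundles on $Z$ are $T$-linearizable, so $T$ acts on the section rings that define $Y_H$ and $S_H$.
\end{proof}

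\begin{lemm}
\label{lem.transport}
Suppose that $Y'\to S'$ refines $Y\to S$. Let $T$ be a $G$-torus on $X$ that acts trivially on $S$ and regularly on the generic fiber of $Y\to S$. Then $T$ acts regularly on the generic fibers of $Y'\to S$ and $S'\to S$, compatibly with the morphism between them.
\end{lemm}

\begin{proof}
Put $K:=k(S)$. Let $D'$ be an ample divisor on $Y'_K$, or the pull-back of an ample divisor on $S'_K$. Let $D$ be the Weil divisor on $Y_K$ obtained by pulling $D'$ back to a common resolution and pushing forward. Since $Y_K\dashrightarrow Y'_K$ is a birational contraction, $R(Y_K,D)=R(Y'_K,D')$. The torus $T_K$ is split, so $D$ is linearly equivalent to a $T_K$-invariant divisor. Thus $T_K$ acts on this ring and on its $\Proj$, which is $Y'_K$, respectively $S'_K$.
\end{proof}

\section{Tori on Fano models}
\label{sect.tori}

\begin{lemm}
\label{lem.canonical}
For every $d$ there is an integer $c(d)\ge d+1$ with the following property. Let $F$ be a $\frac12$-lc Fano variety of dimension at most $d$ over an algebraically closed field of characteristic zero. Let $B\subset\Aut(F)$ be an elementary abelian $\ell$-group, with $\ell>c(d)$. Then $B$ is contained in a torus $T(B)\subseteq\Aut(F)$ which is
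\begin{itemize}
\item centralized by all automorphisms of $F$ that centralize $B$,
\item normalized by all semilinear automorphisms of $F$ that normalize $B$.
\end{itemize}
\end{lemm}

\begin{proof}
Embed $F$ as in Theorem \ref{thm.BAB}. The group $\Aut(F)$ acts linearly on $W:=\rH^0(F,-eK_F)$. Let $\bG_m^s/\bG_m\subset\PGL(W)$ be the torus of transformations that are scalar on each of the $s$ eigenspaces of $B$, and let $D$ be the stabilizer of $F$ in this torus. Then $B\subseteq D\subseteq\Aut(F)$.

The group $D$ is the stabilizer of the line spanned by the Chow form of $F$. So it is the common kernel of the differences of the weights occurring in this form. Since $s$ and the degree of the form are bounded, there are finitely many possibilities for this set of characters. Thus the number of components of $D$ is bounded in terms of $d$. For $\ell$ above this bound, $B$ lies in the identity component $T(B):=D^0$.

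An automorphism centralizing $B$ preserves each eigenspace, hence commutes with $D$. A semilinear automorphism normalizing $B$ permutes the eigenspaces, hence normalizes $D$.
\end{proof}

\begin{conv}
\label{conv.setup}
For this section and the next, we fix:
\begin{itemize}
\item integers $d\ge1$ and $t\ge0$, and a prime $p>c(d)$,
\item a finite group $G$ with a normal elementary abelian $p$-subgroup $A$ of index prime to $p$,
\item an absolutely irreducible representation $U$ of $G/A$ over $\bQ$, of dimension $r\le d$, and a $G$-stable lattice $L\subset U$.
\end{itemize}
\end{conv}

We recall some representation theory. Let a finite group $\Gamma$ act absolutely irreducibly on $U$, preserving $L$, and let $\ell$ be a prime not dividing $|\Gamma|$. For a $\Gamma$-lattice $N$, let $N_U$ be the intersection of $N$ with the $U$-isotypic component of $N_\bQ$. Then $L/\ell L$ is absolutely simple, $N_U/\ell N_U$ is the $L/\ell L$-isotypic component of $N/\ell N$, and
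\begin{equation}
\label{eqn.hom}
\Hom_\Gamma(L,N)\otimes\bF_\ell=\Hom_\Gamma(L/\ell L,N/\ell N).
\end{equation}
Recall also that no prime $\ell>d+1$ divides the order of a finite subgroup of $\GL_d(\bZ)$.

For a $G$-variety $X$, let $A(X)$ be the image of $A$ in $\Bir(X)$. For a fibration $X\dashrightarrow S$, let $A(X/S)$ be the kernel of $A(X)\to A(S)$. These are $\bF_p[G/A]$-modules, and we denote their $L/pL$-isotypic components by $A_U(X)$ and $A_U(X/S)$.

\begin{defi}
\label{def.admissible}
A $G$-variety $X$ is \emph{admissible} if it is rationally connected, of dimension at most $d$, and
\[ \dim(X)-\rk A(X)<r,\qquad \dim(X)-\rk A_U(X)\le t. \]
\end{defi}

Let $X\dashrightarrow S$ be a fibration, with $X$ admissible. Theorem \ref{thm.KZ} gives
\[ \rk A(X/S)\le\dim(X)-\dim(S),\qquad \rk A(S)\le\dim(S). \]
By the first inequality, $S$ is admissible. By the second,
\begin{equation}
\label{eqn.fiber}
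\dim(X)-\dim(S)-\rk A_U(X/S)\le t.
\end{equation}

A \emph{$U$-torus} is a $G$-torus $T$ with $N(T)_\bQ\cong U^j$ for some $j\ge0$. It commutes with $A$, because $A$ acts trivially on $U$. The following lemma is where the size of $U$ enters.

\begin{lemm}
\label{lem.contained}
If $T$ is a $U$-torus on an admissible $G$-variety $X$, then $T[p]\subseteq A_U(X)$.
\end{lemm}

\begin{proof}
The subgroup $T[p]\cdot A(X)$ of $\Bir(X)$ is an elementary abelian $p$-group. By Theorem \ref{thm.KZ}, its rank is at most $\dim(X)<\rk A(X)+r$. So $T[p]/(T[p]\cap A(X))$ has rank less than $r$. It is a quotient module of $T[p]\cong(L/pL)^j$, hence is trivial.
\end{proof}

In particular, if $T$ acts trivially on the base of a fibration $X\dashrightarrow S$, then $T[p]\subseteq A_U(X/S)$. When equality holds, i.e., when $\dim(T)=\rk A_U(X/S)$, we say that $T$ is \emph{full over $S$}.

\begin{prop}
\label{prop.torus}
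Let $Y\to S$ be a Fano model of an admissible $G$-variety $X$, with generic fiber $F$ over $K:=k(S)$. Call a $U$-torus on $X$ \emph{vertical} if it acts trivially on $S$ and regularly on $F$.
\begin{enumerate}
\item There is a vertical $U$-torus $T_Y$ containing all vertical $U$-tori. It is full over $S$.
\item Let $\ell>c(d)$ be a prime. If $B\subset\Aut_K(F)$ is normalized by $G$ and is isomorphic, as a $G$-module, to a sum of copies of $L/\ell L$, then $B\subseteq T_Y$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that any $B$ as in (2) lies in a vertical $U$-torus. Let $\widehat G$ be the group of pairs $(g,\sigma)$, with $g\in G$ and $\sigma$ an automorphism of $\overline K$ extending the action of $g$ on $K$. It is an extension of $G$ by $\Gal(\overline K/K)$, and it acts semilinearly on $F_{\overline K}$, normalizing $B$. Hence it normalizes the torus $T(B)$ of Lemma \ref{lem.canonical}.

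The group $\widehat G$ acts through a finite quotient on the cocharacter lattice $N$ of $T(B)$, which has rank at most $d$. So the image $\Gamma$ of $\widehat G$ in $\GL(N)\times\GL(L)$ is finite, of order prime to $\ell$. Since $\widehat G$ fixes all roots of unity, $T(B)[\ell]=N/\ell N$ as a $\Gamma$-module. Thus $B$ is contained in $N_U/\ell N_U$, that is, in the subtorus with cocharacter lattice $N_U$. The Galois group acts trivially on $U$, hence on $N_U$. This subtorus therefore descends to a \emph{split} torus in $\Aut(F)$, normalized by $G$. It is the base change to $K$ of the $k$-torus $N_U\otimes k^\times$, which is the required vertical $U$-torus.

Apply this to $B=A_U(X/S)$ and $\ell=p$, and call the resulting torus $T_Y$. By Lemma \ref{lem.contained}, it is full over $S$. Any vertical $U$-torus $T'$ centralizes $A_U(X/S)$, hence centralizes $T_Y$, by Lemma \ref{lem.canonical}. So $T'\cdot T_Y$ is again a vertical $U$-torus. Its dimension is at most $\rk A_U(X/S)=\dim(T_Y)$, and we get $T'\subseteq T_Y$. This proves (1), and (2) follows from the first part of the proof.
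\end{proof}

\begin{defi}
\label{def.small}
A simple $G/A$-module of order $\ell^s$, with $\ell$ prime, is \emph{small} if
\[ \ell\le c(d)\qquad\text{and}\qquad s\le \ell t/(\ell-1). \]
\end{defi}

Note that a small module has order prime to $p$ and rank at most $2t$.

\begin{prop}
\label{prop.compare}
Let $X\dashrightarrow X_0$ be a fibration, with $X$ admissible, and let $T$ be a $U$-torus on $X$ that is full over $X_0$. Let $Y\to S$ be a Fano model of $X$ with $k(X_0)\subseteq k(S)$. Assume that the action of $T$ descends to a rational action on $S$, with kernel $\mu$, and that $\mu$ acts regularly on the generic fiber of $Y\to S$. Then:
\begin{enumerate}
\item $\mu^0=T_Y$, and the $U$-torus $T/\mu$ on $S$ is full over $X_0$;
\item all composition factors of $\mu/\mu^0$ are small.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\mu^0\subseteq T_Y$ by Proposition \ref{prop.torus}, and $\dim(T/\mu)\le\rk A_U(S/X_0)$ by Lemma \ref{lem.contained}, applied to $S$. On the other hand,
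\[ \dim(\mu^0)+\dim(T/\mu)=\rk A_U(X/X_0)=\dim(T_Y)+\rk A_U(S/X_0). \]
This proves (1).

Let $\ell>c(d)$ be prime. Then $\mu[\ell]$ is a submodule of $T[\ell]$, hence a sum of copies of $L/\ell L$. Proposition \ref{prop.torus} gives $\mu[\ell]\subseteq T_Y=\mu^0$. Since $\mu\cong\mu^0\times\mu/\mu^0$ as an algebraic group, $\ell$ does not divide the order of $\mu/\mu^0$.

Let $X'$ be a variety with function field $k(X)^{\mu^0}$. A faithful action of a diagonalizable group is generically free. So $\mu/\mu^0$ acts faithfully on $X'$, and the relative dimension of $X'\dashrightarrow S$ is
\[ \dim(X)-\dim(S)-\dim(T_Y)\le t, \]
by \eqref{eqn.fiber}. The geometric generic fiber of $X'\dashrightarrow S$ is dominated by a Fano variety, hence is rationally connected, and $\mu/\mu^0$ acts faithfully on it. By Theorem \ref{thm.KZ}, for every prime $\ell$, the $\ell$-part of $\mu/\mu^0$ has rank at most $\ell t/(\ell-1)$. The same bound holds for its subquotients.
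\end{proof}

\section{The invariant}
\label{sect.inv}

Let $\cG$ be the Grothendieck group of finite $G/A$-modules of order prime to $p$, modulo the classes of small simple modules. It is free on the simple modules of order prime to $p$ that are not small. Let $\bZ_{(p)}^\times$ be the group of rational numbers with numerator and denominator prime to $p$. There is a homomorphism
\[ \lambda\colon\bZ_{(p)}^\times\to\cG,\qquad \lambda(u)=[L/uL]\quad\text{for integers $u$}. \]

\begin{defi}
\label{def.C}
For a finite $\bF_p[G/A]$-module $B$, let $\Delta(B)$ be the set of nonzero elements of the top exterior power of $\Hom_G(L/pL,B)$. We put
\[ \cC(B):=(\Delta(B)\times\cG)/\!\sim,\qquad (\delta,x)\sim(u\delta,x+\lambda(u)),\quad u\in\bZ_{(p)}^\times. \]
\end{defi}

This set depends only on the $L/pL$-isotypic component of $B$. For $B=0$ we have $\Delta(B)=\bF_p^\times$, and we write $1$ for the class of $(1,0)$. An exact sequence $0\to B'\to B\to B''\to0$ gives an associative product
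\[ \cC(B')\times\cC(B'')\to\cC(B),\qquad (\delta',x')\cdot(\delta'',x''):=(\delta'\wedge\delta'',x'+x''). \]
Signs play no role, since $\lambda(-1)=0$.

Let $T$ be a torus with $G$-action such that $N(T)_\bQ\cong U^j$. By \eqref{eqn.hom}, there is a $G$-homomorphism
\[ \phi\colon L^j\to N(T) \]
that is an isomorphism modulo $p$. Its components reduce to a basis of $\Hom_G(L/pL,T[p])$, whose wedge product we denote by $\delta_\phi$. Its cokernel is finite, of order prime to $p$. We define
\[ \theta(T):=(\delta_\phi,[\Coker(\phi)])\in\cC(T[p]). \]

\begin{lemm}
\label{lem.thetaT}
The class $\theta(T)$ is independent of $\phi$. If $\mu\subseteq T$ is a closed $G$-stable subgroup such that all composition factors of $\mu/\mu^0$ are small, then
\[ 0\to\mu^0[p]\to T[p]\to(T/\mu)[p]\to0 \]
is exact, and $\theta(T)=\theta(\mu^0)\cdot\theta(T/\mu)$.
\end{lemm}

\begin{proof}
Let $\phi_0$ be given by a basis of the lattice $\Hom_G(L,N(T))$, which has rank $j$. Any $\phi$ equals $\phi_0\circ h$, for an integral $j\times j$ matrix $h$ with determinant $u$ prime to $p$. Then $\delta_\phi=u\delta_{\phi_0}$. By the theory of elementary divisors, $[\Coker(\phi)]=[\Coker(\phi_0)]+\lambda(u)$. This proves the first claim.

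Let $N'$, $N$, $N''$ be the cocharacter lattices of $\mu^0$, $T$, $T/\mu$. There is an exact sequence
\[ 0\to N'\to N\to N''\to\mu/\mu^0\to0, \]
which gives the exactness modulo $p$. Choose $\phi'\colon L^{j'}\to N'$ as above. Using \eqref{eqn.hom}, choose $\psi\colon L^{j''}\to N$ whose composite $\phi''$ with $N\to N''$ is an isomorphism modulo $p$. For $\phi:=(\phi',\psi)$ we have $\delta_\phi=\delta_{\phi'}\wedge\delta_{\phi''}$ and
\[ [\Coker(\phi)]=[\Coker(\phi')]+[\Coker(\phi'')]-[\mu/\mu^0]. \]
The last term vanishes in $\cG$.
\end{proof}

\begin{theo}
\label{thm.theta}
There is a unique way to assign to every admissible $G$-variety $X$ a class
\[ \theta(X)\in\cC(A(X)) \]
such that $\theta(\mathrm{point})=1$ and
\begin{equation}
\label{eqn.formula}
\theta(X)=\theta(T)\cdot\theta(X_0)
\end{equation}
whenever $X\dashrightarrow X_0$ is a fibration and $T$ is a $U$-torus on $X$ that is full over $X_0$. In particular, $\theta(X)$ is a $G$-equivariant birational invariant.
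\end{theo}

\begin{proof}
We argue by induction on $n:=\dim(X)$. Let $n\ge1$. Suppose that $\theta$ has been defined in dimensions less than $n$, and that \eqref{eqn.formula} holds for total spaces of these dimensions. For a Fano model $Y\to S$ of $X$, put
\[ \theta(Y/S):=\theta(T_Y)\cdot\theta(S)\in\cC(A(X)). \]
Formula \eqref{eqn.formula} forces $\theta(X)=\theta(Y/S)$, which proves uniqueness.

In the situation of Proposition \ref{prop.compare}, we have
\begin{equation}
\label{eqn.key}
\theta(Y/S)=\theta(\mu^0)\cdot\theta(T/\mu)\cdot\theta(X_0)=\theta(T)\cdot\theta(X_0).
\end{equation}
Here the first equality follows from Proposition \ref{prop.compare}(1) and the induction hypothesis for $S\dashrightarrow X_0$. The second follows from Proposition \ref{prop.compare}(2) and Lemma \ref{lem.thetaT}.

Suppose that $Y'\to S'$ refines $Y\to S$. By Lemma \ref{lem.transport}, the hypotheses of Proposition \ref{prop.compare} hold for the fibration $X\dashrightarrow S$, the torus $T_Y$, and the Fano model $Y'\to S'$. So \eqref{eqn.key} gives
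\[ \theta(Y'/S')=\theta(T_Y)\cdot\theta(S)=\theta(Y/S). \]
By Proposition \ref{prop.connected}, all adjoint models of $X$ yield the same class, and we define $\theta(X)$ to be this class.

It remains to check \eqref{eqn.formula}. If $X\dashrightarrow X_0$ is birational, then $T$ is trivial, and $X$ and $X_0$ have the same adjoint models. Otherwise, Lemma \ref{lem.relative} provides an adjoint model to which Proposition \ref{prop.compare} applies, and we conclude by \eqref{eqn.key}.
\end{proof}

Taking $X_0$ to be a point, we get the formula that is used in computations.

\begin{coro}
\label{cor.compute}
If $T$ is a $U$-torus on an admissible $G$-variety $X$ with $T[p]=A_U(X)$, then $\theta(X)=\theta(T)$.
\end{coro}

\begin{exam}
\label{exa.RY}
Let $G=A=(\bZ/p)^n$, let $U$ be trivial, and take $d=n$ and $t=0$. There are no small modules, and $\cC(A)$ is the set of nonzero elements of $\wedge^nA$, up to sign. For a faithful $n$-dimensional representation $V$, take $T$ to be the diagonal torus. We find that $\theta(V)$ is dual to the wedge product of the weights of $V$, which is the invariant of \cite{RY}.
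\end{exam}

\section{Linear actions}
\label{sect.linear}

\subsection*{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm.main}(2)]
Decompose $V=V_1\oplus\dots\oplus V_s$ into irreducible representations, and put $Q:=\prod_i\bP(V_i)$. The kernel of the action of $G$ on $Q$ is the center $C$ of $G$. The character group $C^\vee$ is generated by the central characters $\chi_1,\dots,\chi_s$ of the $V_i$. Hence every character of $C$ is the weight of a $G$-line bundle on $Q$. By Lemma \ref{lem.noname}, applied to $G/C$, the weight determines the line bundle over a dense open subset.

For a sequence $\beta\in(C^\vee)^e$, let $Q_\beta$ be the total space of a sum of line bundles with weights $\beta$. Its $G$-birational type depends only on the $\GL_e(\bZ)$-orbit of $\beta$, as we see by monomial changes of the fiber coordinates. If $e>s$, then $\GL_e(\bZ)$ acts transitively on the sequences that generate $C^\vee$, see \cite[Section 2]{RY}.

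Now $V\times\bA^{n-s}\sim_GQ_\beta$, for the sequence $\beta=(\chi_1,\dots,\chi_s,0,\dots,0)$ of length $n$. Each irreducible summand of $W$ defines a vector bundle on $Q$ which is the tensor product of a $G$-line bundle and a $G/C$-vector bundle. Applying Lemma \ref{lem.noname} over $W$, and then over $Q$, we obtain
\[ W\times\bA^{n-s}\sim_GW\times Q\sim_GQ_{\beta'}, \]
where $\beta'$ lists the $n$ weights of $C$ on $W$. Both $\beta$ and $\beta'$ generate $C^\vee$. If $s<n$, this gives $V\times\bA^{n-s}\sim_GW\times\bA^{n-s}$. If $s=n$, we append a zero to both sequences and get $V\times\bA^1\sim_GW\times\bA^1$.
\end{proof}

\begin{rema}
\label{rem.KT}
The same argument gives $V\times\bA^1\sim_GW\times\bA^1$ whenever $V$ and $W$ are faithful and irreducible and $\bP(V)\cong\bP(W)$ as $G$-varieties. This applies to the twists by characters that are distinguished in \cite[Sections 10, 11]{KT}.
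\end{rema}

\subsection*{The lower bounds}

Let $n\ge2$, put $d:=2n-1$, and let $p>c(d)$ be prime. Write $L_e\subset\bZ^e$ for the lattice of vectors with coordinate sum zero. We consider two families of $G$-varieties $X_a$, indexed by $a\in\bF_p^\times$.

\medskip\noindent
\textbf{(P):} Let $A=L_{n+1}/pL_{n+1}$ and $G=A\rtimes\fS_{n+1}$. With $V_a$ as in the introduction, put
\[ X_a:=\bP(V_a)\times\bP^m,\qquad 0\le m\le n-1. \]
We take $L=L_{n+1}$, so that $r=n$, and $t=m$.

\medskip\noindent
\textbf{(A):} Let $A=\bF_p^n$ and $G=A\rtimes\fS_n$. Let $W_a=k^n$, where $x\in A$ acts by $\mathrm{diag}(\zeta^{ax_i})$ and $\fS_n$ permutes the coordinates. Put
\[ X_a:=W_a\times\bA^m,\qquad 0\le m\le n-2. \]
We take $L=L_n$, so that $r=n-1$, and $t=m+1$.

\medskip
In both cases, the action is faithful and $\dim(X_a)-\rk(A)=m<r$, while $\dim(X_a)-\rk A_U(X_a)=t$. So $X_a$ is admissible.

\begin{prop}
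\label{prop.ratio}
Let $\Sigma\subseteq\bF_p^\times$ be the subgroup generated by $-1$ and the primes $\ell$ for which all composition factors of $L/\ell L$ are small. In both cases, $X_a\sim_GX_b$ implies $a/b\in\Sigma$.
\end{prop}

\begin{proof}
Let $T$ be the diagonal torus of $\PGL_{n+1}$ in case \textbf{(P)}, and of $\mathrm{SL}_n$ in case \textbf{(A)}. It is a $U$-torus on $X_a$. The natural map $\phi\colon L\to N(T)$ is injective, of index $n+1$, respectively $1$.

We have $A_U(X_a)=L/pL$, and $x\in L/pL$ acts on $X_a$ as the element $a\phi(x)$ of $T[p]$. So $T[p]=A_U(X_a)$, and under this identification the reduction of $\phi$ is $a^{-1}\mathrm{id}\in\Hom_G(L/pL,A)$. By Corollary \ref{cor.compute},
\[ \theta(X_a)=(a^{-1}\mathrm{id},[\Coker(\phi)]). \]
Hence $\theta(X_a)=\theta(X_b)$ if and only if $a/b$ is the reduction of some $u\in\bZ_{(p)}^\times$ with $\lambda(u)=0$. We have $\lambda(u)=\sum_\ell v_\ell(u)[L/\ell L]$, and modules for different primes have no common composition factors. So $\lambda(u)=0$ means that $[L/\ell L]=0$ in $\cG$ for every prime $\ell$ with $v_\ell(u)\ne0$.
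\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}(1) and (3)]
Choose a prime $p\equiv1$ modulo $4\cdot c(d)!$. By quadratic reciprocity, $-1$ and all primes $\ell\le c(d)$ are squares modulo $p$. So $\Sigma$ consists of squares. If $a$ is a nonsquare, then $X_a\not\sim_GX_1$. Take $m=n-1$ in case \textbf{(P)}, and $m=n-2$ in case \textbf{(A)}.
\end{proof}

\begin{rema}
\label{rem.many}
Let $s\ge1$. If $p>c(d)$ splits completely in the field generated by the $2s$th roots of unity and the $s$th roots of all primes $\ell\le c(d)$, then $\Sigma$ consists of $s$th powers. So for every $n\ge2$, Theorem \ref{thm.main} holds with arbitrarily many pairwise nonbirational actions in place of two.
\end{rema}

\begin{proof}[Proof of Theorem \ref{thm.classification}]
Let $p>c(2n-1)$, and suppose that $G$ acts generically freely on $\bP(V)$, with $\dim(V)=n+1$. Then $V$ has a nonzero $A$-weight. It can be viewed as a nonconstant vector in $\bF_p^{n+1}$, and its $\fS_{n+1}$-orbit has at most $n+1$ elements. This forces $n$ of the coordinates to be equal. So $V$ is induced from a character of $A\rtimes\fS_n$, and $V\cong V_a$ or $V\cong V_a\otimes\mathrm{sgn}$ for some $a$.

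Inversion of the coordinates gives $\bP(V_a)\sim_G\bP(V_{-a})$. For the converse, recall that $L_{n+1}/\ell L_{n+1}$ is simple if $\ell\nmid n+1$, and otherwise has composition factors of ranks $1$ and $n-1$. As $n-1>2m=2t$, there is always a factor that is not small. Thus $\Sigma=\{\pm1\}$, and we apply Proposition \ref{prop.ratio}.
\end{proof}

\begin{rema}
\label{rem.small}
For $2m+2>n$ and $m<n$ we do not know the exact classification. Small modules cannot be omitted from the definition of $\theta$. Indeed, by Lemma \ref{lem.noname},
\[ \bP(V_a)\times\bP^{n-1}\sim_G\Big\{(z,y)\in\bP(V_a)\times\bP(k^{n+1})\,\Big|\,\sum y_i=0\Big\}, \]
where $\fS_{n+1}$ permutes the $y_i$. The map $(z,y)\mapsto(z_i^2/y_i)$ is a fibration in quadrics over $\bP(V_{2a})$. So when $t=n-1$, no invariant satisfying \eqref{eqn.formula} can separate $a$ from $2a$.
\end{rema}

\section{Subgroups of Cremona groups}
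\label{sect.subgroups}

So far we have used the component of $\theta$ in $\Delta(A)$, which is moved by automorphisms of $G$. To distinguish subgroups, we use the component in $\cG$.

Fix $m\ge0$, and put $s:=2m+5$ and $\Gamma:=\GL_s(\bF_2)$. Let $P$ be the space of linear forms on $P^\vee:=\bF_2^s$, and put
\[ \Omega:=P^\vee\setminus\{0\},\qquad \Omega':=P\setminus\{0\}. \]
Let $L\subset\bZ^\Omega$ and $L'\subset\bZ^{\Omega'}$ be the lattices of vectors with coordinate sum zero. The action on $\Omega$ is doubly transitive, so $U:=L_\bQ$ is absolutely irreducible, of dimension $r=2^s-2$.

The module $L/2L$ consists of the functions on $\bF_2^s$ that vanish at the origin and have sum zero. These are the square-free polynomials of degree less than $s$ without constant term. Filtering by degree, we find the composition factors
\[ \wedge^iP,\qquad 1\le i\le s-1. \]
They are simple and pairwise nonisomorphic, and $\wedge^{s-1}P\cong P^\vee$. For a finite $\Gamma$-module $Q$, let $\nu(Q)$ be the multiplicity of $P$ minus the multiplicity of $P^\vee$ as a composition factor of $Q$. Then
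\begin{equation}
\label{eqn.nu}
\nu(L/uL)=0\quad\text{for all integers $u\ne0$}.
\end{equation}

\begin{lemm}
\label{lem.incidence}
There is an injective $\Gamma$-homomorphism $\phi\colon L\to L'$ whose cokernel is a finite $2$-group with $\nu(\Coker(\phi))=s-2$.
\end{lemm}

\begin{proof}
The matrix with entry $1$ at $(f,v)\in\Omega'\times\Omega$ if $f(v)=1$, and $0$ otherwise, defines $\phi\colon L\to L'$. Its transpose defines $\psi\colon L'\to L$. Given $v,w\in\Omega$, the number of $f$ with $f(v)=f(w)=1$ is $2^{s-1}$ if $v=w$, and $2^{s-2}$ otherwise. Hence $\psi\circ\phi=2^{s-2}$ on $L$. Both cokernels are therefore finite $2$-groups, and in the Grothendieck group of finite $\Gamma$-modules,
\[ [\Coker(\phi)]+[\Coker(\psi)]=(s-2)[L/2L]. \]
The image of $\psi$ in $L/2L$ is the space $P$ of linear forms. So $P$ does not occur in $\Coker(\psi)\otimes\bF_2$. It does not occur in $\Coker(\psi)$ either, since this module is filtered by quotients of $\Coker(\psi)\otimes\bF_2$. Thus $P$ has multiplicity $s-2$ in $\Coker(\phi)$. By symmetry, $P^\vee$ does not occur in $\Coker(\phi)$.
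\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.subgroups}]
We have $n=2(2^s-1)$. Put $d:=n+m$ and $t:=m+2$, and choose a prime $p>c(d)$. It does not divide $|\Gamma|$. Use $\phi$ to identify $B:=L/pL$ with $L'/pL'$. The inclusions $B\subset\bF_p^\Omega$ and $B\subset\bF_p^{\Omega'}$ define monomial representations $R=k^\Omega$ and $R'=k^{\Omega'}$ of $B\rtimes\Gamma$. Let
\[ A:=B\times B,\qquad G:=A\rtimes\Gamma,\qquad V:=R\oplus R,\qquad W:=R\oplus R', \]
where $G$ acts on the two summands through its two projections to $B\rtimes\Gamma$. These representations are faithful, of dimension $n$.

Suppose that the images of $G$ in $\GL(V)$ and $\GL(W)$ are conjugate in $\Cr_{n+m}$. Then
\begin{equation}
\label{eqn.twist}
V^\sigma\times\bA^m\sim_GW\times\bA^m,
\end{equation}
where $V^\sigma$ is the twist of $V$ by some $\sigma\in\Aut(G)$. Both sides are admissible, since $d-\rk(A)=m+2<r$. The modules $P$ and $P^\vee$ have rank $s>2t$, so they are not small. By \eqref{eqn.nu}, $\nu$ induces a map $\cC(A)\to\bZ$.

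The diagonal matrices with determinant $1$ on each of the two summands form a torus whose $p$-torsion is the image of $A$. For $W$, its cocharacter lattice is $L\oplus L'$. Corollary \ref{cor.compute} and Lemma \ref{lem.incidence} give
\[ \nu(\theta(W\times\bA^m))=s-2, \]
which is odd.

For $V^\sigma$, the lattice is $L^\sigma\oplus L^\sigma$. Since $\sigma$ preserves $A$, we have $L^\sigma/pL^\sigma\cong L/pL$, hence $U^\sigma\cong U$. So Corollary \ref{cor.compute} applies again. We may use the same map $L\to L^\sigma$ on both summands, and it follows that $\nu(\theta(V^\sigma\times\bA^m))$ is even. By Theorem \ref{thm.theta}, this contradicts \eqref{eqn.twist}.
\end{proof}

\end{document}
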